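\documentclass[11pt,reqno]{amsart}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[a4paper]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bC}{\mathbf C}
\newcommand{\bT}{\mathbf T}
\newcommand{\Hk}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\fe}{f^{\mathfrak e}}
\newcommand{\SO}{\mathit{SO}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\val}{val}
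\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\D\DeclareMathOperator{\Mat}{M}

\begin{document}

\title[Polynomial bounds for endoscopic transfer]{Polynomial bounds for
endoscopic transfer on $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E35, 22E50, 03C98, 11F72}
\keywords{Endoscopic transfer, orbital integrals, Howe's conjecture,
constructible functions, depth}

\begin{abstract}
Let $\bH$ be an endoscopic group of a connected reductive group $\bG$ over a
$p$-adic field whose residue field has $q$ elements. A test function of
congruence level $n$ and support radius $r$ has a Langlands--Shelstad transfer
of level $An$ and support radius $A(n+r)$, whose supremum is larger by a factor
of at most $q^{A(n+r)}$. The prime $p$ is arbitrary, and over a number field one
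constant $A$ serves all finite places. Hence the transfer of adelic test
functions has polynomial cost. We deduce linear bounds between the levels of
representations related by an endoscopic character identity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $F$ be a finite extension of $\Q_p$. We write $\OO$ for its ring of integers,
$\pp$ for the maximal ideal, $q$ for the order of $\OO/\pp$, and $\val$ for the
valuation onto $\Z$. Algebraic groups are printed in boldface and their groups
of $F$-points in italics. Every connected reductive group $\bG$ below comes with
a closed embedding in some $\GL_d$. For integers $n\ge1$ and $r\ge0$ put
\[
K_n=G\cap\bigl(1+\pp^n\Mat_d(\OO)\bigr),\qquad
B(r)=\{g\in G: g,g^{-1}\in\pp^{-r}\Mat_d(\OO)\}.
\]
Let $\Hk_G(n,r)$ be the space of bi-$K_n$-invariant functions on $G$ supported in
$B(r)$, and let $\norm f$ denote the supremum of $|f|$.

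Fix an endoscopic datum $(\bH,s,\eta)$ for $\bG$ in which
$\eta\colon{}^LH\to{}^LG$ is a unitary $L$-embedding. Such an embedding exists
when the derived group of $\bG$ is simply connected, and in general the transfer
is defined by passing to a $z$-extension with this property
\cite[\S4.4]{LS87}. A function $f^H\in C_c^\infty(H)$ is a \emph{transfer} of
$f\in C_c^\infty(G)$ if
\begin{equation}\label{eq:transfer}
\SO_\delta(f^H)=\fe(\delta):=\sum_\gamma\Delta(\delta,\gamma)\,O_\gamma(f)
\end{equation}
for all strongly $G$-regular $\delta\in H$. Here $O_\gamma$ and $\SO_\delta$ are
the normalized orbital and stable orbital integrals of \S\ref{subsec:orbital},
and $\gamma$ runs over the conjugacy classes related to $\delta$. The transfer
factor $\Delta$ is taken without the term $\Delta_{IV}$ and has absolute value one.

Langlands and Shelstad conjectured that every $f$ has a transfer. This is a
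theorem of Waldspurger \cite{Wal97,Wal06} and Ng\^o \cite{Ngo10}. Its proof does
not estimate $f^H$, and leaves open how the level, the support and the size of
$f^H$ depend on those of $f$. We answer this question.

\begin{theorem}[Effective transfer]\label{thm:main}
There is an integer $A\ge1$, depending only on $F$, $\bG$, the endoscopic datum,
and the chosen embeddings and Haar measures, such that for all $n\ge1$ and
$r\ge0$, every $f\in\Hk_G(n,r)$ has a transfer
\[
f^H\in\Hk_H\bigl(An,\,A(n+r)\bigr)\qquad\text{with}\qquad
\norm{f^H}\le q^{A(n+r)}\norm f .
\]
\end{theorem}

The prime $p$ is arbitrary, and $\bG$ and $\bH$ may be wildly ramified. The level
of $f^H$ does not depend on the support of $f$. Already for $\SL_2$, the level,
the radius and the logarithm of the size must be allowed to grow linearly
(Remark~\ref{rem:sharp}).

Transfers have been computed for several special classes of functions. For
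unramified data, the fundamental lemma describes the transfer of spherical
functions \cite{Hal95,Ngo10}, and Dalal \cite{Dal22} bounded its size. For large
$p$, Ferrari \cite{Fer07} transferred the characteristic functions of principal
congruence subgroups, and Kazhdan--Varshavsky \cite{KV12} transferred
Deligne--Lusztig functions. Quantitative applications of endoscopy have relied on
such formulas, or have let the level vary only at split places; see
\cite{Dal22,Ger23,MS19}. Where they apply, these formulas are more precise than
Theorem~\ref{thm:main}. For general test functions we know of no earlier bound of
the above form, even for large $p$.

For global applications the constant has to be independent of the place.

\begin{theorem}[Uniformity in the place]\label{thm:uniform}
Suppose that $\bG$, the endoscopic datum and the matrix embeddings are defined
over a number field $k$, and that the Haar measures come from invariant forms
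over $k$. Then Theorem~\ref{thm:main} holds for all non-archimedean completions
of $k$ with the same $A$.
\end{theorem}

Let $\mathbb A_{\mathrm f}$ be the ring of finite adeles of $k$. For a nonzero
ideal $\mathfrak a$ of $\OO_k$, let $\Hk_\bG(\mathfrak a)$ be the space of
functions on $\bG(\mathbb A_{\mathrm f})$ that are bi-invariant under the
principal congruence subgroup of level $\mathfrak a$, and vanish at $g$ unless
the entries of $g^{\pm1}$ lie in $\mathfrak a^{-1}\widehat\OO_k$. In the next
statement the groups of integral points have volume one, and the local transfer
factors are normalized so that the fundamental lemma holds at almost all places.

\begin{corollary}[Adelic transfer]\label{cor:adelic}
There are an integer $A$ and a nonzero ideal $\mathfrak d$ such that, for every
$\mathfrak a$ divisible by $\mathfrak d$, every $f\in\Hk_\bG(\mathfrak a)$ has a
transfer $f^H\in\Hk_\bH(\mathfrak a^A)$ with
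$\norm{f^H}\le\mathrm N(\mathfrak a)^A\norm f$.
\end{corollary}

The bound on the level has a spectral consequence. For an irreducible smooth
representation $\pi$, let $\Theta_\pi$ be its character and $n(\pi)$ the least
$n\ge1$ with $\pi^{K_n}\ne0$. Let $\Sigma=\sum b_\sigma\Theta_\sigma$ be a stable
finite linear combination of irreducible characters of $H$, and suppose that
\begin{equation}\label{eq:lift}
\Sigma(f^H)=\sum c_\pi\Theta_\pi(f)\qquad(f\in C_c^\infty(G)),
\end{equation}
where the sum is finite and all $b_\sigma$ and $c_\pi$ are nonzero. If the
$\sigma$ are tempered, there is such an identity with tempered $\pi$
\cite{Art96}.

\begin{corollary}[Levels of endoscopic lifts]\label{cor:depth}
There is a constant $A$, independent of $\Sigma$, with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every $\pi$ in \eqref{eq:lift} satisfies
$\min_\sigma n(\sigma)\le A\,n(\pi)$.
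\item Suppose that $G$ and $H$ have compact centers and that all $\pi$ in
\eqref{eq:lift} are tempered. Then every square-integrable $\pi$ among them
satisfies $n(\pi)\le A\max_\sigma n(\sigma)$.
\end{enumerate}
In the setting of Theorem~\ref{thm:uniform}, $A$ is independent of the place.
\end{corollary}

This is a weak form of depth preservation, valid for all groups and all $p$. For
classical groups and large $p$, sharper comparisons with the depth of the
parameter are due to Ganapathy--Varma \cite{GV17} and Oi \cite{Oi23}.

We now describe the proof. The method comes from the work of Glazer, Lapid, Mao
and Shusterman \cite{GLMS} on the supports of supercuspidal matrix coefficients.
They show that a constructible family of sequences with finite-dimensional span
has a definable threshold for eventual vanishing, common to all its complex
linear combinations. Howe's conjecture provides the finite-dimensionality, and a
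definable function of the level grows at most linearly. We apply this idea to
germs of orbital integrals.

By the existence theorem, the germ of $\fe$ at a point $a$ of the space of stable
classes of $H$ is a linear combination of germs of stable orbital integrals of
cosets $hK_j$. A bounded number of cosets suffices. The argument of \cite{GLMS},
with a rank condition in place of their space of exponential polynomials, gives a
definable radius on which such an identity of germs is an identity of functions.
We then show that the cosets, and a set of points at which the coefficients can
be read off, may be chosen of definably bounded complexity. Cramer's rule bounds
the coefficients, since a nonzero value of a constructible function is a rational
number with controlled denominator. On a compact set of classes, all the bounds
that occur are majorized by one definable function of $n$. This is
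Proposition~\ref{prop:germs}, which does not refer to groups.

Two further points arise. First, transfer factors on the group involve
multiplicative characters and are not constructible. We show that they are
constant on the classes of a definable equivalence relation
(Lemma~\ref{lem:factors}). This is enough, because the threshold allows arbitrary
complex coefficients. Second, the space of stable classes is not compact. We
bring each class into a fixed compact set by a central element of a Levi
subgroup, and return to $H$ with a linear loss of level (Lemma~\ref{lem:lift}).
The translated functions have large support, and Howe's conjecture keeps this
support out of the level. The argument gives no numerical value for $A$, and we
do not treat twisted endoscopy.

Motivic integration was applied to the fundamental lemma by
Cluckers--Hales--Loeser \cite{CHL11}. Gordon--Hales \cite{GH16} used linear
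relations among constructible germs to carry the existence of transfer on Lie
algebras to large positive characteristic. Uniform polynomial bounds for orbital
integrals go back to Shin--Templier and Cluckers--Gordon--Halupczok
\cite{ST16,CGH18}, and the reduction of transfer to germs to Langlands--Shelstad
\cite{LS90}. Effective forms of other classical results in $p$-adic harmonic
analysis are proved in \cite{AGKS}.

Section~\ref{sec:prelim} fixes conventions. Section~\ref{sec:constructible}
contains the model theory, and Section~\ref{sec:orbital} the required facts about
orbital integrals and transfer factors. Section~\ref{sec:compact} treats a
compact set of classes. The two theorems are proved in Section~\ref{sec:main} and
the two corollaries in Section~\ref{sec:applications}.

\section{Groups, lengths, and families of fields}\label{sec:prelim}

For $g\in G$ let $\ell(g)$ be the least $r$ with $g\in B(r)$. This function is
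subadditive and vanishes on $K_1$. Subgroups carry the induced matrix embedding,
and we write $K_n^L$ and $B^L(r)$ when the group $L$ needs to be named. Haar
measures are the absolute values of fixed invariant top forms.

Let $\varphi$ be right $K_j$-invariant and supported in $B(r)$. Its average under
conjugation by $K_j$ lies in $\Hk_G(j,r)$, has the same orbital integrals, and has
supremum at most $\norm\varphi$. So it will suffice to construct right-invariant
transfers.

We prove Theorems~\ref{thm:main} and~\ref{thm:uniform} together. Let $k$ be the
field over which the data are defined. Either $k$ is a $p$-adic field and
$\FF=\{k\}$, or $k$ is a number field and $\FF$ is a set of its non-archimedean
completions. A \emph{constant} is independent of $F\in\FF$ and of $n$, $r$ and
$f$. The letters $A$ and $C$ denote positive integer constants, which may increase
from one statement to the next.

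We use finitely many $k$-varieties and $k$-morphisms. They descend to a finitely
generated subring $R\subset k$, over which the groups remain reductive and the
smooth morphisms remain smooth. For a number field we take $R=\OO_k[1/N_0]$. Put
$S=\operatorname{Spec}R$. In what follows, definable objects may depend on a
parameter in $S(F)$. For $F\in\FF$ this parameter is the inclusion $R\subset F$,
and we omit it from the notation.

\section{Constructible functions and effective germ expansions}
\label{sec:constructible}

\subsection{Results from motivic integration}

We use the generalized Denef--Pas language, interpreted in all $p$-adic fields
with a chosen uniformizer \cite{CH18,CGH18}; see \cite[\S3.1]{GLMS} for a summary.
Its sorts are $F$, $\Z$ and the finite rings $\OO/N\pp$. A function on a definable
set $X$ is \emph{constructible} if it is a finite sum of terms
\begin{equation}\label{eq:constructible}
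x\longmapsto\#Z_x\cdot q^{\alpha(x)}\prod_j\beta_j(x)\prod_i(1-q^{c_i})^{-1}.
\end{equation}
Here $\alpha$ and the $\beta_j$ are definable and integer-valued, the $c_i$ are
nonzero integers, and $Z_x$ is a definable family of subsets of a product of
residue rings. A \emph{constructible condition} is the vanishing of a
constructible function. We write $\N=\Z_{\ge0}$ and quote four results.

\begin{enumerate}[label=\textup{(M\arabic*)}]
\item\label{M:int} (\cite[Theorem~4.1.1]{CH18}, \cite[Proposition~4.3]{GLMS})
Integrate a constructible function over the members of a definable family of
submanifolds of $F^N$ of fixed dimension, with respect to the Serre--Oesterl\'e
measure. If the integrals converge absolutely, they form a constructible function.

\item\label{M:cond} (\cite[Propositions~1.3.1 and~1.4.1]{CGH18},
\cite[Proposition~3.4]{GLMS}) Constructible conditions are closed under universal
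quantification over definable sets. If $P(x,j)$ is a constructible condition on
$X\times\Z$, then ``$P(x,j)$ for all large $j$'' is a constructible condition on
$X$. There is a definable $J\colon X\to\Z$ such that, whenever this condition
holds, $P(x,j)$ holds for all $j\ge J(x)$.

\item\label{M:prep} (\cite[Proposition~1.4.2]{CGH18}) Let $g$ be constructible on
$X\times\N$. For each $x$, the set $\N$ is a union of progressions
\[
\{j\in\N:\alpha_i(\xi,x)\le j\le\beta_i(\xi,x),\ j\equiv e_i\bmod m_i\},
\]
on each of which $g(x,\cdot)$ is a linear combination of functions $j^aq^{bj}$.
The index $i$ and the pair $(a,b)\in\N\times\Q$ range over fixed finite sets, and
$\xi$ over a definable family of subsets of a product of residue rings. The
$\alpha_i$ are definable, and the $\beta_i$ are definable or infinite.

\item\label{M:affine} (\cite[Lemma~3.9]{GLMS}, from \cite[Corollary~5.2.5]{CH18}
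and \cite[\S2.1]{CGH18}) A definable function $M\colon X\times\Z_{\ge1}\to\Z$
satisfies $|M(x,n)|\le A_0n+\beta(x)$ for some integer $A_0$ and some definable
$\beta$. An integer that is definable without parameters is at most
$B_0+\val(N)$ for fixed integers $B_0$ and $N\ge1$.
\end{enumerate}

\subsection{Three consequences}

\begin{lemma}[Linear growth]\label{lem:linear}
If $M\colon\Z_{\ge1}\to\Z$ is definable, then $M(n)\le An$ for a constant $A$ and
all $F\in\FF$.
\end{lemma}

\begin{proof}
By \ref{M:affine}, $M(n)\le A_0n+\beta$ with $\beta$ a definable function on $S$.
This suffices for a single field. If $k$ is a number field, then $S(F)$ is finite
for every $F$. The maximum of $0$ and the values of $\beta$ on $S(F)$ is then
definable without parameters. It is at most $B_0+\val(N)$, which is bounded on
the completions of $k$.
\end{proof}

We shall apply this to the least $M\in\N$ satisfying a given first-order formula.
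For fields outside $\FF$ in which there is no such $M$, we set $M=0$.

\begin{lemma}[Nonzero values]\label{lem:values}
Let $h$ be constructible on $X$. There is a definable $\beta\colon X\to\N$ such
that $q^{-\beta(x)}\le|h(x)|\le q^{\beta(x)}$ whenever $h(x)\ne0$.
\end{lemma}

\begin{proof}
The upper bound follows from $\#(\OO/N\pp)=q^{1+\val(N)}$,
$|\beta_j|\le q^{|\beta_j|}$ and $|1-q^c|^{-1}\le q$. For the lower bound, let
$\alpha_0$ be the maximum of the functions $|\alpha|$ in the terms
\eqref{eq:constructible} of $h$. Let $\Pi$ be the product of the numbers
$q^{|c_i|}-1$ over all factors of all terms. Then $\Pi q^{\alpha_0(x)}h(x)$ is an
integer, and $\Pi$ is at most a fixed power of $q$.
\end{proof}

The volumes of $K_j$ and $B(j)$ are nonzero, and constructible by \ref{M:int}. So
in any of our groups
\begin{equation}\label{eq:volumes}
q^{-Cj}\le\vol K_j\le\vol B(j)\le q^{Cj}\qquad(j\ge1).
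\end{equation}

\begin{lemma}[Small witnesses]\label{lem:witness}
Let $W\subset X\times Y$ be definable, let $h$ be constructible on $W$, and let
$\tau\colon W\to\N$ be definable. There is a definable $\rho\colon X\to\N$ with
the following property. If $h(x,y)\ne0$ for some $y$, then $h(x,y)\ne0$ for some
$y$ with $\tau(x,y)\le\rho(x)$.
\end{lemma}

\begin{proof}
By \ref{M:cond} there is a constructible $g$ on $X\times\N$ such that $g(x,j)=0$
if and only if $h(x,y)=0$ for all $y$ with $\tau(x,y)=j$. Apply \ref{M:prep} to
$g$. Along each progression, $g(x,\cdot)$ satisfies a monic linear recurrence
whose order is at most a fixed integer $o$. If it vanishes at the first $o$
points of the progression, it vanishes on all of it. Hence we may take
\[
\rho(x)=\max_{i,\xi}\bigl(|\alpha_i(\xi,x)|+o\,m_i\bigr).
\]
The maximum is over a finite definable set, so $\rho$ is definable.
\end{proof}

\subsection{The model-theoretic statement}\label{subsec:germs}

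Suppose that we are given
\begin{itemize}
\item definable sets $\Gamma$, $Y$, $Z$ and a definable map
$\ch\colon\Gamma\to F^m$;
\item constructible functions $u_{n,y}(\gamma)$ on
$\Z_{\ge1}\times Y\times\Gamma$ and $v_z(\gamma)$ on $Z\times\Gamma$;
\item definable functions $Z\to\N$ and $\Gamma\to\N$, both denoted by $\tau$;
\item a ball $\Omega=\pp^{-r_0}\OO^m$, where $r_0\in\N$ is a constant.
\end{itemize}
For $a\in F^m$ put $\Gamma(a,j)=\ch^{-1}(a+\pp^j\OO^m)$. Two functions on $\Gamma$
have the same \emph{germ at $a$} if they agree on some $\Gamma(a,j)$. Let $U_n$ be
the complex span of the functions $u_{n,y}$, $y\in Y$, and let $V$ be the span of
the $v_z$. We assume that there is a constant $\kappa$ such that, for all
$F\in\FF$, $n\ge1$ and $a\in\Omega$:
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F:howe} the restriction of $U_n$ to some $\Gamma(a,j)$ is
finite-dimensional;
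\item\label{F:germ} the spaces of germs of $U_n$ and of $V$ at $a$ have dimension
at most $\kappa$.
\end{enumerate}

\begin{proposition}[Effective germ expansions]\label{prop:germs}
There is a constant $A$ with the following property. Let $F\in\FF$, $n\ge1$,
$\phi\in U_n\cap V$ and $b\in\Omega$. Then
\[
\phi=\sum_{i=1}^lc_i\,v_{z_i}\qquad\text{on }\Gamma(b,An)
\]
for some $l\le\kappa$, some $z_i\in Z$ with $\tau(z_i)\le An$, and some complex
numbers $c_i$ with
\[
|c_i|\le q^{An}\sup\{|\phi(\gamma)|:\gamma\in\Gamma,\ \tau(\gamma)\le An\}.
\]
\end{proposition}

As in \cite[Proposition~3.6]{GLMS}, nothing is assumed about the coefficients of
$\phi$ in terms of the $u_{n,y}$, and no bound on the dimension in \ref{F:howe}
is needed.

\begin{proof}
\textbf{Step 1}: \emph{a radius of validity.} Fix $0\le l\le\kappa$. For
$\mathbf z\in Z^l$ let $W$ be the span of $U_n$ and $v_{z_1},\dots,v_{z_l}$. For
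$0\le e\le2\kappa$ let $P_e(n,a,\mathbf z,j)$ be the condition
$\dim W|_{\Gamma(a,j)}\le e$. It says that $\det(w_i(\gamma_{i'}))=0$ for all
members $w_0,\dots,w_e$ of the given spanning family of $W$ and all
$\gamma_0,\dots,\gamma_e\in\Gamma(a,j)$. By \ref{M:cond} it is constructible and
has a definable threshold $J_e(n,a,\mathbf z)$. Put
$J=\max(0,J_0,\dots,J_{2\kappa})$.

Let $F\in\FF$ and $a\in\Omega$, and let $e$ be the dimension of the space of germs
of $W$ at $a$. Then $e\le2\kappa$ by \ref{F:germ}. By \ref{F:howe}, some
$W|_{\Gamma(a,j_0)}$ is finite-dimensional. The kernels of its restrictions to the
sets $\Gamma(a,j)$ increase with $j$, so they stabilize, and their union is the
kernel of the map to germs. Thus $P_e$ holds for all large $j$, and therefore for
$j=J$. The surjection from $W|_{\Gamma(a,J)}$ to the germs is then injective. In
other words,
\begin{equation}\label{eq:radius}
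\text{if $w\in W$ has zero germ at $a$, then $w=0$ on $\Gamma(a,J(n,a,\mathbf z))$.}
\end{equation}

\textbf{Step 2}: \emph{a basis and sample points.} For
$\boldsymbol\gamma\in\Gamma^l$ let $E(\mathbf z,\boldsymbol\gamma)$ be the matrix
$(v_{z_i}(\gamma_{i'}))_{i',i}$. The germs of $v_{z_1},\dots,v_{z_l}$ at $a$ are
linearly dependent if and only if $\det E(\mathbf z,\cdot)$ vanishes on
$\Gamma(a,j)^l$ for all large $j$. By \ref{M:cond}, this is the vanishing of a
constructible function $g(a,\mathbf z)$. By Cramer's rule and
Lemma~\ref{lem:values} there is a definable
$\beta(\mathbf z,\boldsymbol\gamma)\ge0$ such that $E^{-1}$, when it exists, has
operator norm at most $q^\beta$ for the maximum norm.

Apply Lemma~\ref{lem:witness} with $x=(n,a)$ and
$y=(\mathbf z,\boldsymbol\gamma)$, on the set where every $\gamma_i$ lies in
$\Gamma(a,J(n,a,\mathbf z))$. Take $h=g\det E$, and measure the size of $y$ by the
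maximum of $J$, $\beta$, the $\tau(z_i)$ and the $\tau(\gamma_i)$. For $l=0$ we take
$h=1$. Let $\rho(n,a)$ be the maximum of the resulting bounds over
$0\le l\le\kappa$. It is definable.

Now let $F\in\FF$ and $a\in\Omega$, and let $l$ be the dimension of the space of
germs of $V$ at $a$. Some $l$ of the functions $v_z$ have independent germs. They
are then independent on $\Gamma(a,J)$, so $h$ does not vanish identically. Choose a
witness $(\mathbf z,\boldsymbol\gamma)$ of size at most $\rho(n,a)$. The germs of
the $v_{z_i}$ form a basis of the germs of $V$. As $\phi\in V$, the function
$\phi-\sum c_iv_{z_i}$ has zero germ at $a$ for suitable $c_i$. As $\phi\in U_n$,
\eqref{eq:radius} shows that it vanishes on $\Gamma(a,J)$. This set contains
$\Gamma(a,\rho(n,a))$ and the points $\gamma_i$. Evaluating at these points gives
\[
|c_i|\le q^{\rho(n,a)}\max_{i'}|\phi(\gamma_{i'})|.
\]

\textbf{Step 3}: \emph{compactness.} The open balls $a+\pp^{\rho(n,a)}\OO^m$,
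$a\in\Omega$, cover the compact set $\Omega$. So there is a least $M(n)\in\N$ such
that those with $\rho(n,a)\le M(n)$ cover it. The function $M$ is definable, and
$M(n)\le An$ by Lemma~\ref{lem:linear}. Given $b\in\Omega$, choose such a ball
containing $b$. Then $\Gamma(b,An)\subset\Gamma(a,\rho(n,a))$, and the expansion
of Step~2 has the required properties.
\end{proof}

\section{Orbital integrals and transfer factors}\label{sec:orbital}

\subsection{Orbital integrals}\label{subsec:orbital}

Let $\bC_G$ be the spectrum of the ring of class functions on $\bG$, with a fixed
closed embedding in affine space. Write $\ch_G\colon G\to F^m$ for the quotient
map. We say that $\gamma$ lies \emph{over} a subset of $F^m$ if $\ch_G(\gamma)$
belongs to it. The set $\Gamma_G$ of strongly regular semisimple elements is
definable, and the fibers of $\ch_G$ in $\Gamma_G$ are the stable classes. Each
is a closed submanifold of $G$ and a finite union of open and closed conjugacy
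classes. The restriction of $\ch_G$ to a maximal torus is proper, and the
cardinality of its fibers is at most the order of the absolute Weyl group.

For a torus $\bT$ let $\omega_T=\bigwedge d\lambda_i/\lambda_i$, where the
$\lambda_i$ form a basis of $X^*(\bT)$. The square of $\omega_T$ is canonical and
$F$-rational. The measures $dt=|\omega_T^2|^{1/2}$ are preserved by all
isomorphisms of tori. For $\gamma\in\Gamma_G$ with centralizer $T=G_\gamma$, put
\[
O_\gamma(f)=|D_G(\gamma)|^{1/2}\int_{T\backslash G}f(g^{-1}\gamma g)\,\frac{dg}{dt},
\qquad D_G(\gamma)=\det\bigl(1-\Ad(\gamma)|_{\mathfrak g/\mathfrak t}\bigr).
\]
Let $\SO_\gamma$ be the sum of these over the conjugacy classes in the stable
class of $\gamma$.

The measure on the stable class is $|\theta|^{1/2}$, where
$\theta=D_G\,\omega_G^2/\omega_T^2$ is an algebraic section of the square of the
relative canonical bundle of $\ch_G$ on the strongly regular locus. Its density
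with respect to the Serre--Oesterl\'e measure is therefore $q^{\beta/2}$, with
$\beta$ definable and integer-valued. On one geometric class, $\theta$ is a
constant multiple of the square of an $F$-rational invariant form. So the parity
$\epsilon_G\in\{0,1\}$ of $\beta$ is constant on stable classes. Put
\[
O'_\gamma=q^{\epsilon_G(\gamma)/2}O_\gamma,\qquad
\SO'_\gamma=q^{\epsilon_G(\gamma)/2}\SO_\gamma .
\]
These are integrals against a constructible density. By \ref{M:int}, if $f$ runs
through a constructible family of test functions, then the sums of $O'_\gamma(f)$
over the conjugacy classes in a definable family of invariant subsets of stable
classes form a constructible function.

\subsection{Finiteness}

\begin{lemma}[Finiteness]\label{lem:finite}
There is a constant $\kappa_0$ such that the following hold for $F\in\FF$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The maximal tori of $G$ form at most $\kappa_0$ conjugacy classes, and each
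satisfies $\#H^1(F,\bT)\le\kappa_0$.
\item For each $a\in F^m$, the functions $f\in C_c^\infty(G)$ whose orbital
integrals vanish over some neighborhood of $a$ form a subspace of codimension at
most $\kappa_0$.
\item For each $n$ and each compact subset of $F^m$, the distributions $O_\gamma$
with $\gamma$ over this subset span a finite-dimensional space of linear forms on
the bi-$K_n$-invariant test functions.
\end{enumerate}
\end{lemma}

\begin{proof}
We first bound $\#H^1(F,\mathbf X)$, for a linear algebraic $F$-group $\mathbf X$,
in terms of $\dim\mathbf X$ and $\#\pi_0(\mathbf X)$. The number of extensions of
$F$ of a given degree is bounded on $\FF$: it is finite for each $F$, and for
almost all $F$ these extensions are tame. This settles the case of finite groups.
For connected groups we may divide by the unipotent radical. Then $H^1$ is the
torsion subgroup of the Galois coinvariants of the algebraic fundamental group
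\cite[Theorem~1.2]{Kot86}, whose order is bounded in terms of the dimension. The
general case follows by twisting in the sequence
$1\to\mathbf X^\circ\to\mathbf X\to\pi_0(\mathbf X)\to1$.

Applied to a maximal torus and its normalizer, this bound proves (1).

A fiber $X$ of $\ch_G$ meets a bounded number of geometric conjugacy classes, by
the Jordan decomposition and the finiteness of unipotent classes. Centralizers
form an algebraic family, so they have boundedly many components. Hence $X$ is a
union of at most $\kappa_0$ conjugacy classes, and the coinvariants
$C_c^\infty(X)_G$ have dimension at most $\kappa_0$. Let $X$ be the fiber over $a$,
and suppose that $f$ has zero image in these coinvariants. Then
$f=f_0+\sum_i(f_i^{g_i}-f_i)$ with $f_i\in C_c^\infty(G)$, $g_i\in G$ and
$f_0|_X=0$. The compact set $\ch_G(\operatorname{supp}f_0)$ does not contain $a$.
This proves (2).

The strongly regular elements over a compact set are conjugate into a finite
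union of compact subsets of tori. So (3) is a case of Howe's conjecture, proved by
Clozel \cite[Theorem~1]{Clo89}.
\end{proof}

\subsection{Transfer factors}\label{subsec:factors}

The endoscopic datum determines a finite $k$-morphism $\bC_H\to\bC_G$. From now
on $\Gamma_H$ denotes the set of strongly $G$-regular elements of $H$. The related
pairs form the set
\[
\PP=\{(\delta,\gamma)\in\Gamma_H\times\Gamma_G:
\ch_H(\delta)\text{ maps to }\ch_G(\gamma)\}.
\]
For such a pair there is a unique admissible isomorphism
$\iota=\iota_{\delta,\gamma}\colon\bH_\delta\to\bG_\gamma$ with
$\iota(\delta)=\gamma$. These isomorphisms form a $k$-isomorphism of tori over the
variety of related pairs, so $\iota$ is definable. For a root $\alpha$ of
$\bG_\gamma$ in $\bG$, let $F_\alpha$ be its field of definition. For a torus $T$,
let $T_{\mathrm{tu}}$ be the compact open subgroup of elements all of whose
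eigenvalues are congruent to $1$ modulo the maximal ideal.

Fix an integer $N\ge1$. For two elements of $\PP$, write
$(\delta,\gamma)\approx(\delta',\gamma')$ if there is $t\in H_\delta$ such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\delta'$ is stably conjugate to $t\delta$, and $\gamma'$ is conjugate to
$\iota(t\delta)$;
\item $t$ is the $N$-th power of an element of $(H_\delta)_{\mathrm{tu}}$;
\item $(\alpha(\iota(t\delta))-1)/(\alpha(\gamma)-1)$ is an $N$-th power in
$F_\alpha^\times$ for every root $\alpha$;
\item $\epsilon_H(\delta')=\epsilon_H(\delta)$ and
$\epsilon_G(\gamma')=\epsilon_G(\gamma)$.
\end{enumerate}
The pair $(t\delta,\iota(t\delta))$ has the same tori and the same isomorphism
$\iota$ as $(\delta,\gamma)$. It follows that $\approx$ is an equivalence
relation. It is definable. Indeed, the endomorphisms of
$\mathfrak g/\mathfrak g_\gamma$ commuting with $G_\gamma$ form the product of the
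fields $F_\alpha$ over the Galois orbits of roots, and (c) says that
$(\Ad\iota(t\delta)-1)(\Ad\gamma-1)^{-1}$ is an $N$-th power in this algebra. We
call the equivalence classes \emph{pieces}.

\begin{lemma}[Transfer factors are constant on pieces]\label{lem:factors}
There are constants $N$ and $\kappa_1$ such that the following hold for $F\in\FF$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The function $\Delta$ is constant on each piece.
\item Every point of $\bC_H(F)$ has a neighborhood such that the pairs
$(\delta,\gamma)$ with $\delta$ over this neighborhood lie in at most $\kappa_1$
pieces. In particular, only finitely many pieces occur over a compact set.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The factor $\Delta(\delta,\gamma)$ depends only on the stable class of
$\delta$ and the conjugacy class of $\gamma$. Put $T=H_\delta$. Compute the factors
of $(\delta,\gamma)$ and $(t\delta,\iota(t\delta))$ with the same admissible
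embedding of $\bT$ in the quasi-split inner form of $\bG$, and with the same
$a$-data and $\chi$-data. The terms $\Delta_I$ and $\Delta_{III_1}$ do not depend
on $t$. By the definitions of $\Delta_{II}$ and $\Delta_{III_2}$
\cite[\S\S3.2--3.5]{LS87},
\[
\frac{\Delta(t\delta,\iota(t\delta))}{\Delta(\delta,\gamma)}
=\mu(t)\prod_\alpha\chi_\alpha\Bigl(
\frac{\alpha(\iota(t\delta))-1}{\alpha(\gamma)-1}\Bigr).
\]
The product is over the Galois orbits of roots that do not come from $\bH$. The
character $\mu$ of $T$ corresponds to the cocycle $W_F\to\widehat T$ by which
$\eta\circ\xi_H$ differs from $\xi_G$, where $\xi_H\colon{}^LT\to{}^LH$ and
$\xi_G\colon{}^LT\to{}^LG$ are the embeddings attached to the $\chi$-data. It
suffices to arrange that $\chi_\alpha^N=1$ and that $\mu^N$ is trivial on
$T_{\mathrm{tu}}$.

Take $\chi_\alpha=1$ for asymmetric roots. For a symmetric root, $\chi_\alpha$
must extend the sign character of the quadratic extension
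$F_\alpha/F_{\pm\alpha}$. Any such extension has finite order, because
$F_\alpha^\times$ is profinite modulo the norms. The restriction of $\mu$ to the
profinite group $T_{\mathrm{tu}}$ also has finite order. For one field there are
finitely many classes of tori, so a suitable $N$ exists.

If $k$ is a number field, we may therefore discard finitely many places. Let
$N_1$ be a common multiple of the orders of the finite subgroups of
$\GL_e(\Z)$, where $e$ is the absolute rank of $\bG$. Assume that $p\nmid2N_1$,
that inertia acts trivially on $\widehat G$ and $\widehat H$, and that
$\eta(1\rtimes w)=1\rtimes w$ for $w$ in the inertia group. The splitting field
$E$ of $\bT$ has degree dividing $N_1$, so it is tame. We can choose tamely
ramified $\chi_\alpha$ with $\chi_\alpha^4=1$. If $F_\alpha/F_{\pm\alpha}$ is
unramified, take the unramified quadratic character. If it is ramified, the
quotient of $F_\alpha^\times$ by the norms and the principal units has order four,
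and any extension to this quotient will do.

The formulas of \cite[\S\S2.5--2.6]{LS87} express $\xi_G(1\rtimes w)$, for
$w\in W_E$, through the values of the $\chi_\alpha$ on conjugates of $w$. They give
$\xi_G(1\rtimes w)=1\rtimes w$ for $w$ in the wild inertia group, and the same holds
for $\xi_H$. So the cocycle of $\mu$ is trivial on wild inertia. Its restriction to
$W_E$ corresponds to $\mu\circ\mathrm N_{E/F}$. By class field theory this character
is trivial on $X_*(\bT)\otimes(1+\pp_E)$, which contains $T_{\mathrm{tu}}$. Thus
$\mu(t)^{[E:F]}=1$ for $t\in T_{\mathrm{tu}}$, and any multiple of $4N_1$ works at
these places.

(2) Choose representatives $T$ of the classes of maximal tori in $H$. The
admissible $F$-embeddings $\iota\colon\bT\to\bG$ are geometrically conjugate, so
they form at most $\#H^1(F,\bT)$ conjugacy classes. By Lemma~\ref{lem:finite}(1),
every element of $\PP$ is conjugate under $H\times G$ to a pair
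$(\delta,\iota(\delta))$ with $\delta\in T$, for one of boundedly many
$(T,\iota)$.

Fix $(T,\iota)$ and a point $a$. The group $(T_{\mathrm{tu}})^N$ is open and
$\ch_H|_T$ is proper. So the elements of $T$ over a small neighborhood of $a$ lie
in the cosets of $(T_{\mathrm{tu}})^N$ through the boundedly many points of $T$
over $a$. Within one coset, the piece of $(\delta,\iota(\delta))$ is determined by
the two parities in (d) and by the classes of the numbers
$\alpha(\iota(\delta))-1$ modulo $N$-th powers. The orders of the groups
$F_\alpha^\times/(F_\alpha^\times)^N$ are bounded on $\FF$.
\end{proof}

\section{Transfer over a compact set of classes}\label{sec:compact}

Fix a constant $r_0\in\N$. We write $\Omega$ for the ball $\pp^{-r_0}\OO^m$ in the
affine space containing $\bC_H$ or $\bC_G$, as appropriate. The second part of the
next proposition is used only for Corollary~\ref{cor:depth}(2).

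\begin{proposition}[Transfer over $\Omega$]\label{prop:compact}
There is a constant $A$ such that the following hold for $F\in\FF$, $n\ge1$ and
$r\ge0$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For $f\in\Hk_G(n,r)$ there is $\varphi\in\Hk_H(An,An)$ with
$\norm\varphi\le q^{A(n+r)}\norm f$ and $\SO_\delta(\varphi)=\fe(\delta)$ for all
$\delta\in\Gamma_H$ over $\Omega$.
\item Let $\varphi\in\Hk_H(n,r)$, and let $\Lambda$ be a function on $\PP$ that is
constant on pieces. Suppose that $f_0\in C_c^\infty(G)$ satisfies
\[
O_\gamma(f_0)=\sum_\delta\Lambda(\delta,\gamma)\SO_\delta(\varphi)
\qquad(\gamma\in\Gamma_G),
\]
where $\delta$ runs over the stable classes related to $\gamma$. Then there is
$f\in\Hk_G(An,An)$ such that $O_\gamma(f)=O_\gamma(f_0)$ for $\gamma$ over
$\Omega$, and $O_\gamma(f)=0$ for the other $\gamma\in\Gamma_G$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We apply Proposition~\ref{prop:germs} with $\Gamma=\Gamma_H$ and $\ch=\ch_H$.
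For $y=(g,\xi)\in G\times\PP$ and $z=(h,j)\in H\times\Z_{\ge1}$ put
\[
u_{n,y}(\delta)=\sum_{\gamma:\,(\delta,\gamma)\approx\xi}
O'_\gamma(1_{K_ngK_n}),\qquad
v_z(\delta)=\SO'_\delta(1_{hK_j}),\qquad\tau(z)=\ell(h)+j.
\]
The sum is over conjugacy classes. Both families are constructible by
\S\ref{subsec:orbital}. By Lemma~\ref{lem:values} and \ref{M:affine}, there is a
definable function $\tau\colon\Gamma_H\to\N$ such that
\begin{equation}\label{eq:tau}
\sum_{\gamma:\,(\delta,\gamma)\in\PP}O'_\gamma(1_{B(j)})\le q^{Cj+\tau(\delta)}
\qquad(j\ge1).
\end{equation}

Only $\kappa_1$ pieces occur over a small neighborhood of a given point. For each
of them, Lemma~\ref{lem:finite}(3) shows that the functions $u_{n,(g,\xi)}$,
$g\in G$, span a finite-dimensional space over this neighborhood, and
Lemma~\ref{lem:finite}(2) shows that their germs span a space of dimension at most
$\kappa_0$. Lemma~\ref{lem:finite}(2) for $H$ bounds the dimension of the germs of
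$V$. So \ref{F:howe} and \ref{F:germ} hold.

Put
\[
\phi(\delta)=q^{\epsilon_H(\delta)/2}\fe(\delta)
=\sum_\gamma q^{(\epsilon_H(\delta)-\epsilon_G(\gamma))/2}
\Delta(\delta,\gamma)\,O'_\gamma(f).
\]
The coefficient of $O'_\gamma(f)$ is constant on pieces. Only finitely many pieces
contribute, since $f$ has compact support and $\bC_H\to\bC_G$ is finite. Hence
$\phi\in U_n$. By the theorem of Waldspurger and Ng\^o, $f$ has a transfer, so
$\phi\in V$. By \eqref{eq:tau},
$|\phi(\delta)|\le q^{1+C(n+r)+\tau(\delta)}\norm f$.

Let $A_1$ be the constant of Proposition~\ref{prop:germs}. Partition $\Omega$ into
cosets $\Omega_b=b+\pp^{A_1n}\OO^m$. For each $b$ the proposition gives elements
$(h_{b,i},j_{b,i})$ and coefficients $c_{b,i}$. Define
\[
\varphi=\sum_b1_{\ch_H^{-1}(\Omega_b)}\cdot\sum_ic_{b,i}\,1_{h_{b,i}K_{j_{b,i}}}.
\]
The sets $\ch_H^{-1}(\Omega_b)$ are disjoint unions of fibers of $\ch_H$. So
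$\SO'_\delta(\varphi)$ equals $\phi(\delta)$ over $\Omega$ and vanishes elsewhere.
The function $\varphi$ is supported in $B(A_1n)$, and
\[
\norm\varphi\le\kappa\,q^{1+2A_1n+C(n+r)}\norm f .
\]
The coordinates of $\ch_H$ are fixed polynomials in the entries of $h^{\pm1}$.
Therefore
\[
\ch_H(hK_j)\subset\ch_H(h)+\pp^{\,j-C(1+\ell(h))}\OO^m .
\]
It follows that $\varphi$ is right $K_{An}$-invariant for a constant $A$. Averaging
as in Section~\ref{sec:prelim} proves (1).

(2) Take $\Gamma=\Gamma_G$ and $\ch=\ch_G$. For $(h,\xi)\in H\times\PP$ and
$(g,j)\in G\times\Z_{\ge1}$ put
\[
u_{n,(h,\xi)}(\gamma)=\sum_{\delta:\,(\delta,\gamma)\approx\xi}
\SO'_\delta(1_{K_nhK_n}),\qquad v_{(g,j)}(\gamma)=O'_\gamma(1_{gK_j}).
\]
Let $\tau(g,j)=\ell(g)+j$, and let $\tau=0$ on $\Gamma_G$. The first function is an
integral over a definable finite union of stable classes, so it is constructible.
The map $\bC_H(F)\to\bC_G(F)$ is proper, with fibers of bounded cardinality. Hence
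\ref{F:howe} and \ref{F:germ} follow from Lemmas~\ref{lem:finite}
and~\ref{lem:factors}(2), applied at each point of a fiber. The function
$\gamma\mapsto O'_\gamma(f_0)$ lies in $V$, and it lies in $U_n$ by hypothesis. The
construction in (1), carried out on $G$, now gives $f$.
\end{proof}

\section{The transfer theorem}\label{sec:main}

\subsection{Reductions over a number field}\label{subsec:reductions}

Suppose that $k$ is a number field. Once Theorem~\ref{thm:main} is proved, any
finite set of places may be discarded in Theorem~\ref{thm:uniform}. We may also
divide the places into finitely many sets.

Let $\bG^*$ be the quasi-split inner form of $\bG$. After inverting an integer, the
isomorphisms $\bG\to\bG^*$ in the class of the inner twist form a torsor of finite
type under the adjoint group. By Lang's theorem and Hensel's lemma it has an
$\OO$-point at almost every place. At almost every place, such an isomorphism
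preserves the groups $K_n$ and the Haar measure. It changes $\ell$ by a bounded
factor, since it and its inverse are given by integral polynomials of bounded
degree. It identifies the transfer factors up to a scalar of absolute value one. So
we may assume that $\bG$ is quasi-split.

Let $E/k$ be a finite Galois extension splitting $\bH$. Each completion of $k$ is a
completion of the decomposition field of a place of $E$ above it. Replacing $k$ by
these finitely many fields in turn, we may assume that $E\otimes_kF$ is a field for
all $F\in\FF$.

In both the local and the global case, fix a Borel pair of $\bH$ over $k$, and let
$\mathbf A_0$ be the maximal $k$-split subtorus of its torus. It remains a maximal
split torus over each $F\in\FF$. Thus all standard parabolic subgroups $Q=LU$ of
$H$, and the maximal split central tori $A_L$ of their Levi subgroups, are defined
over $k$.

\subsection{Newton strata}\label{subsec:newton}

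Let $\delta$ be an element of a maximal torus $T\subset H$. Define
$\nu_\delta\in X_*(\bT)\otimes\Q$ by
$\langle\lambda,\nu_\delta\rangle=\val(\lambda(\delta))$ for
$\lambda\in X^*(\bT)$. It is defined over $F$, so it is conjugate under $H$ to a
unique dominant element $\nu$ of $X_*(\mathbf A_0)\otimes\Q$. This element depends
only on the stable class of $\delta$. It lies in $N_1^{-1}X_*(\mathbf A_0)$, with
$N_1$ as in the proof of Lemma~\ref{lem:factors}.

For a dominant $\nu$ in this lattice, let $Q=LU$ be the standard parabolic subgroup
whose Levi subgroup is the centralizer of $\nu$. Let $L(\nu)$ be the set of
$l\in L$ such that, for each $w$, all eigenvalues of $l$ on the weight-$w$ space of
$\nu$ in $F^d$ have valuation $w$. This set is open and closed, and it is definable
for fixed $\nu$. Its strongly regular elements are those with $\nu_l=\nu$. So each
strongly regular conjugacy class of $H$ meets exactly one of the sets $L(\nu)$. An
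element of $\bH(\bar F)$ that conjugates one strongly regular element of $L(\nu)$ to
another must fix $\nu$. Hence conjugacy and stable conjugacy of such elements are
the same in $L$ as in $H$.

On $L(\nu)$ the eigenvalues of $\Ad(l)$ on $\mathfrak u$ have absolute value less
than one. The modulus $m_\nu=|\det\Ad(l)|_{\mathfrak u}|$ is constant there, and
\begin{equation}\label{eq:disc}
|D_H(l)|=m_\nu^{-1}|D_L(l)|\qquad(l\in L(\nu)).
\end{equation}

We can write
\begin{equation}\label{eq:nu}
\nu=\lambda+\nu_0,
\end{equation}
where $\lambda\in X_*(\mathbf A_L)$ is dominant, and $\nu_0$ is dominant, has
centralizer $L$, and belongs to a finite set independent of $F$. To see this, choose
a basis of $X_*(\mathbf A_L)\otimes\Q$ made of integral central cocharacters of
$\bH$ and integral positive multiples of fundamental coweights. The coordinates of
$\nu$ at the coweights are positive. Reduce all its coordinates into $(0,1]$.

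For a uniformizer $\varpi$ and $z=\lambda(\varpi)$ we have $L(\nu)=zL(\nu_0)$. The
set $\ch_L(L(\nu_0))$ is bounded, and the least $r_0\in\N$ for which it lies in
$\pp^{-r_0}\OO^m$ is definable. By Lemma~\ref{lem:linear}, $r_0$ may be taken to be
a constant.

\subsection{From a Levi subgroup to the group}

The next lemma is a quantitative form of the passage from $L$ to $H$ along
contracting elements, which is used in \cite{Cas77} and studied in \cite{He19}. Its
point is the uniformity in $z$. Fix $\nu_0$ and $Q=LU$ as above. Let $A_L^+$ be the
set of $z\in A_L$ with $|\alpha(z)|\le1$ for all weights $\alpha$ of $A_L$ in
$\mathfrak u$.

\begin{lemma}[Lifting cosets]\label{lem:lift}
There is a constant $A$ such that, for $F\in\FF$ and $n\ge1$, some integer
$j\in[n,An]$ has the following property. Let $l_0\in L(\nu_0)\cap B^L(n)$ and
$z\in A_L^+$. Then $l_0K_j^L\subset L(\nu_0)$, and there is a nonempty right
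$K_{An}^H$-invariant set $X\subset l_0K_1^H$ such that every bounded Borel class
function on $H$ has the same average on $zX$ as on $zl_0K_j^L$.
\end{lemma}

\begin{proof}
Let $\bar U$ be opposite to $U$. For $(\bar u,l,u)\in\bar U\times L\times U$ put
$y=zl$ and
\[
\Psi_z(\bar u,l,u)=l\,(y^{-1}\bar uy)\,u\,(yu^{-1}y^{-1})\,\bar u^{-1}.
\]
With $x=\bar u\,yuy^{-1}$ we have $z\Psi_z(\bar u,l,u)=x\,zl\,x^{-1}$.

The element $z$ enters only through $\Ad(z)$ on $\mathfrak u$ and $\Ad(z)^{-1}$ on
$\bar{\mathfrak u}$. These act on the weight spaces by the scalars
$\alpha(z)\in\OO$. Using exponential coordinates on $U$ and $\bar U$, replace the
scalars by an arbitrary tuple $c=(c_\alpha)$ of elements of $\OO$. This embeds the
maps $\Psi_z$ in an analytic family $\Psi_c$ with a compact parameter space. In the
left trivialization, the differential of $\Psi_c$ at $(1,l,1)$ is
\[
\bigl(c\Ad(l)^{-1}-1\bigr)\oplus1\oplus\bigl(1-c\Ad(l)\bigr)
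\quad\text{on}\quad\bar{\mathfrak u}\oplus\mathfrak l\oplus\mathfrak u .
\]
The operator $c$ commutes with $\Ad(l)$. So the differential is invertible for
$l\in L(\nu_0)$.

The set $L(\nu_0)\cap B^L(n)$ is compact and open. By the inverse function theorem
with parameters, there is $j\ge n$ such that the following holds for all $c$ and
$l_0$. The coset $l_0K_j^L$ lies in $L(\nu_0)$, and on the box
$K_j^{\bar U}\times l_0K_j^L\times K_j^U$ the map $\Psi_c$ is injective, its Jacobian
with respect to invariant forms has constant nonzero absolute value, and its image
lies in $l_0K_1^H$. There are finitely many boxes. For each of them, the pairs
$(c,h)$ with $h$ in the image of $\Psi_c$ form a compact open set. So all the images
are right invariant under one group $K_{j'}^H$.

When $c$ comes from $z\in A_L^+$, these properties are expressed by a first-order
formula in $(n,j,j')$. The least possible value of $j+j'$ is thus a definable
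function of $n$, and it is at most $An$ by Lemma~\ref{lem:linear}. Let $X$ be the
image of the box under $\Psi_z$. The map $\Psi_z$ carries the uniform probability
measure on the box to that on $X$. Since $z\Psi_z(\bar u,l,u)$ is conjugate to $zl$,
the two averages agree.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:uniform}}

We use the parabolic descent of transfer in the following standard form; see
\cite[I.3.1]{MW16}. Let $L$ be a standard Levi subgroup of $H$. If no maximal torus
of $L$ has an admissible $F$-embedding in $G$, then $\fe$ vanishes on $L$. Otherwise
choose such an embedding, and let $M$ be the centralizer of the image of $A_L$. Then
$M$ is a Levi subgroup of $G$, and $L$ belongs to an endoscopic datum for $M$. The
restriction of $\Delta$ agrees with a transfer factor $\Delta_M$ for this datum, and
\begin{equation}\label{eq:descent}
\fe(\delta)=\sum_\gamma\Delta_M(\delta,\gamma)\,O^M_\gamma(f_P)
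\qquad(\delta\in L\cap\Gamma_H).
\end{equation}
Here $P=MN_P$ is a parabolic subgroup, $K$ is a special maximal compact subgroup in
good position with respect to $M$, and
\[
f_P(x)=c_P\,\bigl|\det\Ad(x)|_{\mathfrak n_P}\bigr|^{1/2}
\int_K\int_{N_P}f(g^{-1}xvg)\,dv\,dg,
\]
where $K$ has mass one and $c_P$ accounts for the Haar measures. We regard $A_L$ as
a central torus of $M$. By \cite[Lemma~4.4.A]{LS87},
$\Delta_M(z\delta,z\gamma)=\zeta(z)\Delta_M(\delta,\gamma)$ for $z\in A_L$, where
$\zeta$ is a unitary character.

Over a number field, $\bG$ is quasi-split by \S\ref{subsec:reductions}. So the
embedding, $M$, $P$ and the datum for $M$ can be chosen over $k$. At almost all
places we may take $K=\bG(\OO)$, which normalizes $K_n$, and then $c_P\le q^C$ by
\eqref{eq:volumes}. At any one place, conjugation by $K$ shifts levels and radii by
a bounded amount. The projections from $P$ to $M$ and $N_P$ are fixed morphisms.
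Together with \eqref{eq:volumes}, this gives, for $f\in\Hk_G(n,r)$,
\begin{equation}\label{eq:constant-term}
f_P\in\Hk_M\bigl(n+C,\,C(r+1)\bigr),\qquad\norm{f_P}\le q^{C(r+1)}\norm f .
\end{equation}

Let $f\in\Hk_G(n,r)$. The eigenvalues of an element of $B(r)$ have valuations in
$[-r,r]$. So $\fe$ vanishes on $L(\nu)$ unless $\norm\nu\le Cr$, for a fixed norm on
$X_*(\mathbf A_0)\otimes\Q$. There are at most $q^{C(r+1)}$ such $\nu$. Fix one on
whose stratum $\fe$ is nonzero, write it as in \eqref{eq:nu}, and put
$z=\lambda(\varpi)\in A_L^+$. Then $\ell(z)\le C(r+1)$ in both $H$ and $M$, and
$m_\nu^{-1}\le q^{C(r+1)}$.

The function $x\mapsto\zeta(z)f_P(zx)$ satisfies \eqref{eq:constant-term} with a
larger $C$. Apply Proposition~\ref{prop:compact}(1) to it, for the pair $(M,L)$ and
the constant $r_0$ of \S\ref{subsec:newton}. Only finitely many triples
$(M,L,\nu_0)$ occur. By \eqref{eq:descent} we obtain a constant $A_1$ and a function
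$\varphi\in\Hk_L(A_1n,A_1n)$ such that $\norm\varphi\le q^{A_1(n+r)}\norm f$ and
\begin{equation}\label{eq:levi-transfer}
\SO^L_{z^{-1}\delta}(\varphi)=\fe(\delta)\qquad(\delta\in L(\nu)\cap\Gamma_H).
\end{equation}

Let $j$ be given by Lemma~\ref{lem:lift} at level $A_1n$. Put
\[
\varphi_1(l)=m_\nu^{-1/2}\,1_{L(\nu)}(l)\,\varphi(z^{-1}l).
\]
The measure $\varphi_1\,dl$ is a linear combination of the uniform probability
measures on disjoint cosets $zl_0K_j^L$, with $l_0\in L(\nu_0)\cap B^L(A_1n)$. By
\eqref{eq:volumes}, the absolute values of the coefficients have sum at most
$q^{C(n+r)}\norm f$. Replace each of these measures by the uniform probability
measure on the set $zX$ of Lemma~\ref{lem:lift}. The result is a measure
$\varphi_\nu\,dh$ on $H$. The function $\varphi_\nu$ is right $K_{Cn}$-invariant and
supported in $B(C(n+r))$. Since $\vol X\ge\vol K_{Cn}$, another use of
\eqref{eq:volumes} gives $\norm{\varphi_\nu}\le q^{C(n+r)}\norm f$.

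The measures $\varphi_\nu\,dh$ and $\varphi_1\,dl$ have the same integral against
every bounded Borel class function on $H$. Apply Weyl's integration formula in $H$
and in $L$, and recall that the strongly regular classes in $L(\nu)$ inject into
those of $H$. It follows that the orbital integrals of $\varphi_\nu$ vanish on the
classes that do not meet $L(\nu)$, and that
\[
|D_H(\delta)|^{1/2}O^H_\delta(\varphi_\nu)=|D_L(\delta)|^{1/2}O^L_\delta(\varphi_1)
\qquad(\delta\in L(\nu)\cap\Gamma_H).
\]
By \eqref{eq:disc}, $O^H_\delta(\varphi_\nu)=O^L_{z^{-1}\delta}(\varphi)$. Sum over
the stable class of $\delta$ and use \eqref{eq:levi-transfer}. Thus
$\SO_\delta(\varphi_\nu)=\fe(\delta)$ on the stable classes that meet $L(\nu)$, and
$\SO_\delta(\varphi_\nu)=0$ on all others.

Hence $\sum_\nu\varphi_\nu$ is a transfer of $f$. Its average under conjugation by
$K_{Cn}$ satisfies all three bounds. This proves Theorem~\ref{thm:main}. With the
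reductions of \S\ref{subsec:reductions}, it proves Theorem~\ref{thm:uniform}. \qed

\begin{remark}[The orders of growth]\label{rem:sharp}
Let $\bG=\SL_2$, and let $\bH$ be the diagonal torus with its standard
$L$-embedding. The transfer is unique, and it equals $f_P$ for the upper triangular
subgroup $P$. For $f=1_{K_n}$ it is a positive multiple of $1_{K_n^H}$, so the level
is at least $n$. For $f=1_{B(r)}\in\Hk_G(1,r)$ it is nonzero at
$\operatorname{diag}(\varpi^r,\varpi^{-r})$, and its value at $1$ is a fixed positive
multiple of $q^r$. So the radius and the logarithm of the size are at least linear
in $r$.
\end{remark}

\section{Adelic transfer and levels of endoscopic lifts}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:adelic}]
Choose $\mathfrak d$ so that, at each place $v\nmid\mathfrak d$, the characteristic
function of $\bH(\OO_v)$ is a transfer of that of $\bG(\OO_v)$. Let $n_v$ be the
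valuation of $\mathfrak a$ at $v$. By \eqref{eq:volumes}, $f$ is a linear combination
of at most $\mathrm N(\mathfrak a)^C$ characteristic functions of double cosets of
level $\mathfrak a$, with coefficients at most $\norm f$. Each of these functions is
a product of local factors. For $v\nmid\mathfrak a$ the factor is the characteristic
function of $\bG(\OO_v)$. For $v\mid\mathfrak a$ it lies in $\Hk_G(n_v,n_v)$, and
Theorem~\ref{thm:uniform} gives a transfer in $\Hk_H(An_v,2An_v)$ with supremum at
most $q_v^{2An_v}$. The change of Haar measures at such a place costs at most
$q_v^C$, again by \eqref{eq:volumes}. Multiply over $v$ and sum over the double
cosets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:depth}]
Put $\Theta=\sum c_\pi\Theta_\pi$.

(1) Let $n=n(\pi)$ for some $\pi$ in the sum. The characters of the irreducible
representations with $K_n$-fixed vectors are linearly independent on
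bi-$K_n$-invariant test functions, and the other characters vanish on them. So
$\Theta(f)\ne0$ for some $r$ and some $f\in\Hk_G(n,r)$. By
Theorems~\ref{thm:main} and~\ref{thm:uniform}, $f$ has a bi-$K_{An}$-invariant
transfer $f^H$. Since $\Sigma(f^H)\ne0$, some $\sigma$ has a nonzero $K_{An}$-fixed
vector.

(2) Call a strongly regular element elliptic if its centralizer is compact. The
Euler--Poincar\'e functions of Schneider--Stuhler \cite[\S III.4]{SS97} give a
function $f_\Theta\in C_c^\infty(G)$ with
\begin{equation}\label{eq:EP}
O_\gamma(f_\Theta)=
\begin{cases}
\vol(G_\gamma)^{-1}|D_G(\gamma)|^{1/2}\,\overline{\Theta(\gamma)},
&\gamma\text{ elliptic},\\
0,&\text{otherwise}.
\end{cases}
\end{equation}
Define $f_\Sigma$ on $H$ in the same way, and put $n=\max_\sigma n(\sigma)$.

We may take $f_\Sigma$ to be bi-$K_{n+C}$-invariant. Indeed, let $x$ be a special
vertex of a chamber, and suppose that $\sigma$ has a nonzero vector fixed by the
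group $U_x^{(e)}$ of \cite{SS97}. Its Euler--Poincar\'e function is a sum, over faces
$\mathcal S$ of the chamber, of bi-$U_{\mathcal S}^{(e)}$-invariant functions. The
filtrations $U_{\mathcal S}^{(e)}$ and $K_e$ are contained in one another up to a
constant shift. For one field this follows from \cite[\S6.1]{GLMS} and the
description of these groups by root depths. At almost all places of a number field,
$K_e=U_x^{(e-1)}$ for a hyperspecial vertex $x$, and the root depths vary by at most
one on an adjacent chamber.

By Weyl's integration formula, \eqref{eq:lift} implies
\[
|D_G(\gamma)|^{1/2}\Theta(\gamma)
=\sum_\delta\Delta(\delta,\gamma)\,|D_H(\delta)|^{1/2}\Sigma(\delta),
\]
where $\delta$ runs over the stable classes related to $\gamma$. Let $N(\delta)$ be
the number of conjugacy classes in the stable class of $\delta$. It depends only on
the stable class of the torus $H_\delta$, so it is constant on pieces. Since $\Sigma$
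is stable and $H_\delta\cong G_\gamma$, we obtain
\[
O_\gamma(f_\Theta)=\sum_\delta
N(\delta)^{-1}\,\overline{\Delta(\delta,\gamma)}\,\SO_\delta(f_\Sigma)
\qquad(\gamma\in\Gamma_G).
\]
The eigenvalues of elliptic elements are units. As in \S\ref{subsec:newton}, all
elliptic elements therefore lie over $\Omega$ for a constant $r_0$. By
Proposition~\ref{prop:compact}(2), there is a bi-$K_{An}$-invariant function $f$ with
the same strongly regular orbital integrals as $f_\Theta$.

Let $\pi$ be a square-integrable member of the sum. By \eqref{eq:EP} and Weyl's
integration formula, $\Theta_\pi(f)$ is the elliptic inner product of $\Theta_\pi$
with $\Theta$. For this inner product, $\Theta_\pi$ has norm one and is orthogonal to
the other irreducible tempered characters \cite[\S6]{Art93}. So
$\Theta_\pi(f)=\overline{c_\pi}\ne0$, and $\pi^{K_{An}}\ne0$.
\end{proof}

\end{document}
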